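\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ii}{\mathrm i}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\A}{\mathsf A}
\newcommand{\B}{\mathsf B}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bu}{\mathbf u}
\newcommand{\by}{\mathbf y}
\newcommand{\vac}{|\varnothing\rangle}
\newcommand{\sgc}{\sigma_{\mathrm c}}
\allowdisplaybreaks
\title[The Gumbel to Tracy--Widom transition]{The Gumbel to Tracy--Widom transition for frozen-corner alternating sign matrices}
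\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine how the frozen boundary and its Tracy--Widom fluctuations emerge when an $n\times n$ alternating sign matrix receives a weight $x$ for each entry $-1$. For $x=x_n\le2$, the largest frozen corner square has GUE Tracy--Widom fluctuations whenever $x\sqrt n\to\infty$. This condition is sharp. When $x\sqrt n$ has a finite positive limit, we obtain an explicit one-parameter family of different laws. For smaller $x$ the fluctuations are Gumbel, down to a second threshold $n\sqrt x\sim\frac\pi2\log n$. Below it, as long as $n\sqrt x\to\infty$, the corner has size $o(n)$ and a Rayleigh law. The proof rests on an exact alternating expansion of the frozen-corner probability for all $0<x<4$. A positivity property of the corner transfer matrix makes its partial sums alternately upper and lower bounds.
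\end{abstract}
\maketitle

\section{Introduction}
The $x$-enumeration of alternating sign matrices (ASMs) gives a matrix with $k$ entries $-1$ the weight $x^k$ \cite{MRR}. It joins three classical models: random permutations at $x=0$, uniform ASMs at $x=1$, and domino tilings of the Aztec diamond at $x=2$. It is the domain-wall six-vertex model with weights $1,1,\sqrt x$ and anisotropy $\Delta=1-x/2$. The largest square of zeros at a corner has side of order $\sqrt n$ in a random permutation matrix. In a uniform ASM its side has order $n$, with Tracy--Widom fluctuations. We describe the passage from one behaviour to the other.

Much is known for fixed weights. Colomo and Pronko expressed the frozen-corner probability as a multiple integral \cite{CP08} and predicted the arctic curve \cite{CP10}. Aggarwal \cite{Agg} proved their prediction at $x=1$; for limit shapes see \cite{BO,Buf}. Johansson \cite{J05} found the edge fluctuations at $x=2$. At $x=1$, Ayyer, Chhita and Johansson \cite{ACJ} treated the maximum of the top path. Colomo and Pronko \cite{CP24,CP25} conjectured a determinant for a frozen square and derived its GUE Tracy--Widom limit, and Li \cite{Li} proved the conjecture. Liao \cite{Liao} then obtained the Airy line ensemble. Liao and Zhang \cite{LZ} extended this to a range of six-vertex weights which, in our family, is $x\ge1$. Their proof uses stochastic monotonicity, and they list the rest of the disordered phase as open.

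Our main result, Theorem~\ref{thm:limits}, covers $x<1$ and lets $x$ vanish with $n$. The Tracy--Widom law persists exactly while $x\gg n^{-1/2}$. At $x\asymp n^{-1/2}$ it is replaced by a family $F_\lambda$ whose defining integrals contain the scattering factor of the repulsive Lieb--Liniger gas. The usual physical explanation of edge universality is that the outermost paths are so dilute that they behave as free fermions \cite{St}. On this scale their interaction survives in the limit. Below it we find Gumbel fluctuations, and finally a sharp threshold at which the macroscopic frozen corner disappears. Johansson's determinantal interpolation between the Gumbel and Tracy--Widom laws \cite{J07} is a different one, since its upper tail is exponential. Gorin and Kenyon \cite{GK} studied the regime in which $x\to0$ before $n\to\infty$.

As in \cite{Li}, the results concern the intersection of the frozen boundary with the diagonal. We do not treat other points of the arctic curve, or the two windows $n\sqrt x=O(1)$ and $n\sqrt x/\log n\to\pi/2$.

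The determinant of \cite{CP25,Li} is specific to $x=1$. We replace it by a finite alternating series whose $k$th term is a $2k$-fold integral. The main difficulty with such a series is to control its terms of high order. We avoid this by proving that the frozen-corner partition function is a positive semidefinite kernel in the parameters of the rows and columns meeting the corner. The ordinary reflection argument in the diagonal would require $x\ge1$. Ours uses the Yang--Baxter algebra and holds for $0<x<4$. Every remainder of the series is then, up to sign, a sum of squared norms, so only terms of fixed order need asymptotic analysis. The expansion was suggested by the quantum Gelfand--Levitan series of Creamer, Thacker and Wilkinson \cite{CTW}.

Section~\ref{sec:results} states the results. Section~\ref{sec:positive} proves positivity, and Section~\ref{sec:integrals} derives the integrals. Section~\ref{sec:kernel} gives estimates uniform in $x$. Sections~\ref{sec:edge} and~\ref{sec:small} prove the limit laws.

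\section{The enumeration problem and the limit laws}\label{sec:results}
An ASM is a square matrix $(a_{ij})$ whose partial row and column sums all lie in $\{0,1\}$ and whose full row and column sums equal $1$. Let $\PP_{n,x}$ be the probability measure on $n\times n$ ASMs proportional to $x^{\#\{a_{ij}=-1\}}$. Following \cite{Li}, put
\[
 \xi_n=\min\{\max(i,j):a_{ij}\ne0\},
\]
so that $\xi_n>s$ means that the top-left $s\times s$ block vanishes. For $0<x<4$ write
\begin{gather*}
 x=4\sin^2\eta,\qquad 0<\eta<\tfrac\pi2,\qquad \gamma=\tfrac\pi2-\eta,\qquad
 \alpha=\frac\pi{2\gamma},\qquad c=\sin2\eta,\qquad \zeta_p=\tan\alpha p,\\
 a(u)=\sin(\gamma-u),\qquad b(u)=\sin(\gamma+u),\qquad
 \varphi(u)=\frac c{a(u)b(u)},\qquad f(u)=\frac{\sin(u+2\eta)}{\sin u}.
\end{gather*}
For $0\le i,j<n$, let $H_{ij}$ be the coefficient of $\zeta_p^i\zeta_q^j$ in $\alpha^{-1}\cos\alpha p\cos\alpha q\,\varphi(p+q)$. The matrix $H$ is positive definite, by \eqref{eq:laplace} below. Define
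\begin{gather*}
 K(p,q)=\frac\alpha{\cos\alpha p\cos\alpha q}\sum_{i,j<n}(H^{-1})_{ij}\zeta_p^{n-1-i}\zeta_q^{n-1-j},\qquad
 G(p)=\left(\frac{\sin p}{a(p)\zeta_p}\right)^n\left(\frac{a(p)f(p)}{b(p)}\right)^s,\\
 \theta(p)=\frac{\sin(\gamma/2+p)}{\sin(3\gamma/2-p)},\qquad
 \psi_y(p)=\frac{\theta(p)^y}{\sin(3\gamma/2-p)}\quad(y=0,1,\ldots).
\end{gather*}
For $k$-tuples $\bp,\bq$ put
\[
 N(\bp;\bq)=\det[K(p_i,q_j)]\prod_{i,j}b(p_i+q_j),\qquad
 D(\bp)=\prod_{i<j}\sin(p_j-p_i+2\eta).
\]
Let $\CC_1,\ldots,\CC_k$ be positively oriented Jordan curves around $0$ in the strip $|\re p|<\gamma/2$. Call them \emph{admissible} if, for $i<j$, the closed region bounded by $\CC_i$, translated by $-2\eta$, does not meet $\CC_j$. Small circles are admissible. Set $S_0=1$ and
\begin{equation}\label{eq:Sk}
 S_k=\sum_{0\le y_1\le\cdots\le y_k}\oint\frac{N(\bp;\bq)}{D(\bp)D(\bq)}
 \prod_{i=1}^kG(p_i)G(q_i)\psi_{y_i}(p_i)\psi_{y_i}(q_i)\frac{dp_i\,dq_i}{(2\pi\ii)^2},
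\end{equation}
with $p_i,q_i\in\CC_i$. The sums converge because $|\theta|<1$ in the strip.

\begin{theorem}\label{thm:exact}
Let $0<x<4$ and $1\le s\le n$. The number $S_k$ does not depend on the admissible contours, is nonnegative, and vanishes for $k>s$. For every $m\ge0$,
\begin{equation}\label{eq:bonf}
 \sum_{k=0}^{2m+1}(-1)^kS_k\le\PP_{n,x}(\xi_n>s)\le\sum_{k=0}^{2m}(-1)^kS_k.
\end{equation}
In particular, $\PP_{n,x}(\xi_n>s)=\sum_{k=0}^s(-1)^kS_k$.
\end{theorem}

\subsection*{The crossover distribution}
For $0<\lambda\le\infty$ put $F_\lambda(t)=\sum_{k\ge0}(-1)^k\mathcal S_k(t;\lambda)$, where $\mathcal S_0=1$ and
\begin{equation}\label{eq:limit}
\begin{split}
 \mathcal S_k(t;\lambda)=\int_{t\le r_1\le\cdots\le r_k}\!\!dr\int
 &\det\left[\frac1{V_i+W_j}\right]
 \frac{\prod_{i,j}\bigl(1+\frac{V_i+W_j}\lambda\bigr)}
 {\prod_{i<j}\bigl(1+\frac{V_i-V_j}\lambda\bigr)\bigl(1+\frac{W_i-W_j}\lambda\bigr)}\\
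 &\times\prod_{i=1}^ke^{(V_i^3+W_i^3)/3-r_i(V_i+W_i)}\frac{dV_i\,dW_i}{(2\pi\ii)^2}.
\end{split}
\end{equation}
All $V_i,W_i$ run upwards along one vertical line in the right half-plane. For $\lambda=\infty$ the inner integral is $\det[K_{\Ai}(r_i,r_j)]$, with $K_{\Ai}$ the Airy kernel. Thus $F_\infty$ is the GUE Tracy--Widom distribution function \cite{TW}.

\begin{proposition}\label{prop:F}
For $0<\lambda<\infty$ the series converges absolutely, and $F_\lambda$ is a continuous probability distribution function. As $t\to+\infty$,
\begin{equation}\label{eq:tail}
 1-F_\lambda(t)\sim\frac{e^{-\frac43t^{3/2}}}{8\pi\lambda t}.
\end{equation}
\end{proposition}
The corresponding denominator for $F_\infty$ is $16\pi t^{3/2}$. Hence no two of these laws are related by an increasing affine change of variable.

\subsection*{Fluctuations of the frozen corner}
Let $\ell_u(v)=\log\frac{\sin(u+v)}{\sin(u-v)}$, and set
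\[
 \Theta(v)=\ell_{\gamma/2}(v)+\ell_{3\gamma/2}(v),\qquad
 \Lambda(v)=\ell_{\gamma/2}(v)-\ell_{\pi/4}(\alpha v).
\]
Then $G(\gamma/2-v)=e^{s\Theta(v)-n\Lambda(v)}$. Put $\sigma(v)=\Lambda'(v)/\Theta'(v)$ and $E_v=\sigma(v)\Theta-\Lambda$, so that $v$ is a critical point of $E_v$. Define
\begin{gather*}
 \sgc=\sigma(0)=\frac{\cot(\gamma/2)-\alpha}{\cot(\gamma/2)+\cot(3\gamma/2)},\qquad
 \kappa=\frac{(E_0'''(0)/2)^{1/3}}{\Theta'(0)},\qquad
 \mu_n(v)=\frac{e^{2nE_v(v)}}{2\pi nc\,E_v''(v)\sin2v}.
\end{gather*}
As $x\to0$, we have $\sgc\to\frac14-\frac1{2\pi}$ and $\kappa\sim(16\pi x)^{-1/3}$.

\begin{theorem}\label{thm:limits}
Let $x=x_n\in(0,2]$, and evaluate all the preceding quantities at $x_n$.
\begin{enumerate}
\item If $(4nx^2/\pi)^{1/3}\to\lambda\in(0,\infty]$, then for every $t\in\mathbb R$,
\[
 \PP_{n,x}\left(\frac{n\sgc-\xi_n}{\kappa n^{1/3}}\le t\right)\longrightarrow F_\lambda(t).
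\]
\item Suppose that $nx^2\to0$ and $\liminf n\sqrt x/\log n>\pi/2$. For large $n$ the equation $\mu_n(v)=1$ has a smallest positive root $v_n$, and for every $t\in\mathbb R$,
\[
 \PP_{n,x}\bigl(2\Theta(v_n)(n\sigma(v_n)-\xi_n)\le t\bigr)\longrightarrow\exp(-e^{-t}).
\]
\item If $n\sqrt x\to\infty$ and $\limsup n\sqrt x/\log n<\pi/2$, then for every $t>0$,
\[
 \PP_{n,x}\bigl(\xi_n>t\,x^{-1/4}e^{n\sqrt x/\pi}\bigr)\longrightarrow e^{-t^2}.
\]
\end{enumerate}
\end{theorem}
The case $x=1$ of the first assertion is the Tracy--Widom corollary of \cite{Li}.

\begin{corollary}[Threshold for a macroscopic frozen corner]\label{cor:threshold}
Suppose that $x\to0$, $n\sqrt x\to\infty$ and $n\sqrt x/\log n\to\beta\in[0,\infty]$. If $\beta<\pi/2$, then $\log\xi_n/\log n\to\frac12+\frac\beta\pi$ in probability. If $\beta>\pi/2$, then in probability
\[
 \frac{\xi_n}n\longrightarrow\frac14-\frac{\cos\vartheta+\vartheta\sin\vartheta}{2\pi}>0,
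 \qquad\text{where}\quad\sin\vartheta-\vartheta\cos\vartheta=\frac\pi{2\beta},\quad0\le\vartheta<\frac\pi2.
\]
\end{corollary}

\section{Partition functions and positivity}\label{sec:positive}
\subsection{Row operators}
Attach parameters to the rows and columns, and put $z=b/a$. An entry in row $p$ and column $q$ has weight $c/a(p+q)$ if it is nonzero. A zero entry has weight $1$ if the partial row and column sums at that entry agree, and weight $z(p+q)$ otherwise. Let $Z(P;Q)$ be the total weight of the ASMs with row parameters $P$ and column parameters $Q$. When all parameters vanish, $z=1$ and $c/a=\sqrt x$, and we recover $\PP_{n,x}$.

A set in the argument of a scalar function indicates a product over its elements. For example, $f(I-J)=\prod_{p\in I,q\in J}f(p-q)$. With $\Pi(P)=\prod_{i<j}\sin(p_j-p_i)$, the Izergin--Korepin formula \cite{Iz,KBI} reads
\begin{equation}\label{eq:IK}
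 Z(P;Q)=\frac{b(P+Q)}{\Pi(P)\Pi(Q)}\det[\varphi(p_i+q_j)].
\end{equation}
In particular, $Z$ is symmetric in each set of parameters.

Let $\A(p)$ and $\B(p)$ append a row of sum $0$ and $1$, respectively. They act on the space spanned by the vectors $|X\rangle$, where $X$ is the set of columns with partial sum $1$. The operators $\B(p)$ commute, $\A(p)\vac=\vac$, and
\begin{equation}\label{eq:AB}
 \A(p)\B(p')=f(p'-p)\B(p')\A(p)-\frac c{\sin(p'-p)}\B(p)\A(p').
\end{equation}
If the columns form a left block $Q$ and a right block $L$, then
\begin{equation}\label{eq:twoblock}
 \B(P)\vac=\sum_{I\subset P}f\bigl(I-(P\setminus I)\bigr)z(I+L)\;
 \B_Q(I)\vac\otimes\B_L(P\setminus I)\vac.
\end{equation}
These are the Yang--Baxter commutation relation and the Izergin--Korepin two-site formula \cite{IK,KBI}, in our normalization. The weights are invariant under transposition, so both identities also hold for columns.

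\subsection{Removing the corner}
Fix a set $L$. Place rows $P$ above rows $L$, and columns $Q$ to the left of columns $L$, with $|P|=|Q|$. Let $Z^\circ(P;Q)$ be the total weight of those ASMs whose $P\times Q$ block vanishes.

\begin{lemma}\label{lem:corner}
Summing over $I\subset P$ and $J\subset Q$ with $|I|=|J|$, we have
\[
 Z(P\cup L;Q\cup L)=\sum_{I,J}f\bigl(I-(P\setminus I)\bigr)f\bigl(J-(Q\setminus J)\bigr)
 z(I+L)z(J+L)\,Z(I;J)\,Z^\circ(P\setminus I;Q\setminus J).
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:twoblock} to the rows $P$. In the term indexed by $I$, the columns $Q$ cross only the rows $I\cup L$, and each row of $I$ has sum $1$ in these columns. Read by columns, this part is a component of $\B(Q)\vac$ on the row blocks $I$ and $L$. Apply \eqref{eq:twoblock} to it. The block $I$ contributes $Z(I;J)$. There remain the rows $P\setminus I$ crossing the columns $L$, the columns $Q\setminus J$ crossing the rows $L$, and the $L\times L$ block. A zero corner has weight $1$, so their total weight is $Z^\circ(P\setminus I;Q\setminus J)$.
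\end{proof}

The next identity is a form of the antisymmetrization relation of Cantini, Colomo and Pronko \cite{CCP}. For $|P|=k$ put
\[
 \Psi_\by(P)=c^k\sum\prod_{i<j}f(p_i-p_j)\prod_i\psi_{y_i}(p_i),
\]
where the sum is over all orderings $(p_1,\ldots,p_k)$ of $P$.

\begin{lemma}\label{lem:cauchy}
For $k$-element subsets $P,Q$ of $(-\gamma/2,\gamma/2)$,
\begin{equation}\label{eq:cauchy}
 Z(P;Q)=\sum_{y_1>\cdots>y_k\ge0}\Psi_\by(P)\Psi_\by(Q).
\end{equation}
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:corner} with $L=\{-\gamma/2\}$. On its left side, move the extra row to the top and the extra column to the right. Their common entry has $z=0$ and $c/a=1$, so it must equal $1$. The other entries of that row and column have weight $1$. Hence the left side is $Z(P;Q)$.

On the right, $z(p+L)=\theta(p)$. We have $Z^\circ(\varnothing;\varnothing)=1$ and $Z^\circ(p;q)=c^2\psi_0(p)\psi_0(q)$, while $Z^\circ$ vanishes on larger sets. Writing $I=P\setminus\{p\}$ and $J=Q\setminus\{q\}$, we obtain
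\[
 \bigl(1-\theta(P)\theta(Q)\bigr)Z(P;Q)
 =\sum_{p\in P,\,q\in Q}c^2\psi_0(p)\psi_0(q)f(I-p)f(J-q)\theta(I)\theta(J)Z(I;J).
\]
The right side of \eqref{eq:cauchy} obeys the same recursion, as is seen by separating $y_k=0$ from $y_k\ge1$. Since $|\theta|<1$, induction on $k$ proves the identity.
\end{proof}

\begin{lemma}\label{lem:psd}
For distinct parameters $L\subset(-\gamma/2,\gamma/2)$, the kernel $Z^\circ(P;Q)$ is positive semidefinite on the $k$-element subsets of this interval.
\end{lemma}
\begin{proof}
Let $T(Y,X)$ be the total weight of the $L\times L$ block when the columns $X$ and the rows $Y$ enter it with partial sum $1$. This is the corner transfer matrix, and
\[
 Z^\circ(P;Q)=\sum_{X,Y}\langle X|\B_L(P)\vac\,T(Y,X)\,\langle Y|\B_L(Q)\vac.
\]
Rotate the block by a half-turn. This complements all partial sums and preserves the weights. All lines now enter with partial sum $0$, and the same rule determines the row sums from $Y$ and the column sums from $X$.

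The rows form a word in $\A$ and $\B$ applied to $\vac$. By \eqref{eq:AB} this vector is $\sum_{I\subset L}m_Y(I)\B(I)\vac$, with real coefficients that do not depend on the columns. Read each term by columns and repeat the reduction. The row and column parameters coincide, so
\[
 T(Y,X)=\sum_{|I|=|J|}m_Y(I)\,Z(I;J)\,m_X(J).
\]
Lemma~\ref{lem:cauchy} shows that this matrix is positive semidefinite.
\end{proof}

\subsection{A family of seminorms}
Let $U$ consist of $n$ distinct real numbers near $0$. From now on $P$ denotes the first $s$ of them, and $L=U\setminus P$. For each $k$, take the real vector space with basis $[I]$, where $I\subset P$ and $|I|=k$. It carries two positive semidefinite forms,
\[
 \langle[I],[J]\rangle=\frac{Z(U\setminus I;U\setminus J)}{Z(U;U)},\qquad
 \langle[I],[J]\rangle_0=\frac{Z^\circ(P\setminus I;P\setminus J)}{Z(U;U)}.
\]
As $U\to0$, the number $\|[\varnothing]\|_0^2$ tends to $\PP_{n,x}(\xi_n>s)$. Define operators and seminorms by
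\begin{gather*}
 R_y[I]=c\sum_{u\in P\setminus I}\psi_y(u)\,z(u+L)\,f\bigl(u-(P\setminus(I\cup\{u\}))\bigr)\,[I\cup\{u\}],\\
 \|X\|_y^2=\sum_{m\ge0}\ \sum_{y>y_1>\cdots>y_m\ge0}\|R_{y_m}\cdots R_{y_1}X\|_0^2.
\end{gather*}
Inserting \eqref{eq:cauchy} in Lemma~\ref{lem:corner} shows that the last sum equals $\|X\|^2$ when $y=\infty$. Grouping its terms according to $y_1$ gives
\begin{equation}\label{eq:recursion}
 \|X\|_0\le\|X\|_y\le\|X\|,\qquad
 \|X\|_y^2=\|X\|^2-\sum_{y'\ge y}\|R_{y'}X\|_{y'}^2.
\end{equation}
Iteration yields, for every $m\ge1$,
\begin{equation}\label{eq:iterate}
 \|[\varnothing]\|_0^2=\sum_{k<m}(-1)^k\!\!\sum_{y_1\le\cdots\le y_k}\!\!\|R_{y_k}\cdots R_{y_1}[\varnothing]\|^2
 +(-1)^m\!\!\sum_{y_1\le\cdots\le y_m}\!\!\|R_{y_m}\cdots R_{y_1}[\varnothing]\|_{y_m}^2.
\end{equation}

\section{From partition functions to contour integrals}\label{sec:integrals}
For $|\re u|<\gamma$ we have the Laplace representation \cite{ZJ}
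\begin{equation}\label{eq:laplace}
 \varphi(u)=\cot(\gamma-u)+\cot(\gamma+u)=\int_{\mathbb R}e^{u\omega}w(\omega)\,d\omega,\qquad
 w(\omega)=\frac{\sinh\eta\omega}{\sinh(\pi\omega/2)}>0.
\end{equation}
Thus $H$ and $M=[\varphi(u+u')]_{u,u'\in U}$ are Gram matrices of linearly independent functions in $L^2(w)$. Put $\Omega(\zeta)=\prod_{u\in U}(\zeta-\zeta_u)$ and $h_p(\zeta)=(\Omega(\zeta)-\Omega(\zeta_p))/(\zeta-\zeta_p)$, and define
\begin{gather*}
 K_U(p,q)=\frac{\alpha^2}{\cos\alpha p\cos\alpha q}\sum_{u,u'\in U}
 \frac{h_p(\zeta_u)(M^{-1})_{uu'}h_q(\zeta_{u'})}{\cos\alpha u\cos\alpha u'},\\
 g(p)=\frac{\sin(p-U)}{\Omega(\zeta_p)\,b(p+U)},\qquad G_U(p)=g(p)z(p+L)f(p-P).
\end{gather*}
Let $N_U$ be $N$ with $K_U$ in place of $K$. As $U\to0$ we have $G_U\to G$ away from the poles. Passing to divided differences in the sum over $u,u'$ gives $K_U\to K$, since $h_p\to\sum_{i<n}\zeta_p^{n-1-i}\zeta^i$.

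For a tuple $\bu$ in $P$, set $e(\bu)=\Pi(\bu)[\{u_1,\ldots,u_k\}]/g(\bu)$. This vector is antisymmetric in $\bu$. We claim that
\begin{equation}\label{eq:nodes}
 \langle e(\bu),e(\bu')\rangle=N_U(\bu;\bu'),\qquad
 R_ye(\bu)=\sum_{u\in P}\frac{\psi_y(u)\Res_uG_U}{\prod_i\sin(u-u_i+2\eta)}\,e(\bu,u).
\end{equation}
For the first identity let $\pi_u=\sin(u-(U\setminus\{u\}))$. Formula \eqref{eq:IK} and Jacobi's complementary minor identity give
\[
 \frac{Z(U\setminus I;U\setminus J)}{Z(U;U)}
 =\frac{b(I+J)\det[\pi_u(M^{-1})_{uu'}\pi_{u'}]_{u\in I,u'\in J}}{\Pi(I)\Pi(J)\,b(I+U)\,b(J+U)}.
\]
The signs from the two Vandermonde quotients cancel Jacobi's sign. For $u\in U$, the polynomial $h_u$ equals $\Omega'(\zeta_u)$ at $\zeta_u$ and vanishes at the other zeros of $\Omega$. Also $\pi_u=g(u)b(u+U)\,\alpha\Omega'(\zeta_u)/\cos^2\alpha u$. This proves the first identity. The second is the definition of $R_y$, since $\Res_0f=c$.

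\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Replace $G,N$ by $G_U,N_U$ in \eqref{eq:Sk}, and integrate in the order $p_1,p_2,\ldots$, and then likewise in $\bq$. By admissibility, a later variable creates no pole inside the current contour. An earlier variable, already evaluated at $u\in P$, creates a possible pole at $u-2\eta$, which the zero of $f(p-u)$ cancels. Thus only the residues at distinct points of $P$ contribute. By \eqref{eq:nodes} the result is
\[
 \sum_{y_1\le\cdots\le y_k}\|R_{y_k}\cdots R_{y_1}[\varnothing]\|^2.
\]
This is nonnegative, does not depend on the contours, and vanishes for $k>s$. The last term of \eqref{eq:iterate} has sign $(-1)^m$. Letting $U\to0$ proves the theorem.
\end{proof}
We shall use the following consequence. If $S_k$ has a limit for each fixed $k$, and these limits are summable, then $\PP_{n,x}(\xi_n>s)$ converges to their alternating sum.

\section{The kernel and the phase}\label{sec:kernel}
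From now on $\eta\le\pi/4$. Positive constants $C,c_0$ may depend on $k$, $t$ and the limiting contours, but not on $n$.

\subsection{Comparison with a Cauchy kernel}
We compare $w$ with an exactly solvable weight, as is done for fixed parameters in \cite{LZ}. Uniformity as $\eta\to0$ requires a second comparison weight. Let $d(p)=\gamma/2-|\re p|$.

\begin{lemma}\label{lem:kernel}
Suppose that $n\eta\ge1$, that $p,q$ have bounded imaginary parts, and that $d(p),d(q)\ge n^{-1/2}$. Then
\[
 \left|K(p,q)-\frac\alpha{\cos\alpha(p+q)}\right|\le\frac C{\sqrt{n\eta\,d(p)d(q)}}.
\]
\end{lemma}
\begin{proof}
Let $w_0=1/(2\cosh\gamma\omega)$ and $w_1=\omega/(2\sinh\gamma\omega)$. Their Laplace transforms are $\alpha/\cos\alpha u$ and its square. Since $\eta\le\gamma$,
\begin{equation}\label{eq:weights}
 0\le\frac1w-\frac1{w_0}=\frac{\sinh(\gamma-\eta)\omega}{\sinh\eta\omega}\le\frac1{2\eta w_1}.
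\end{equation}
The map $u\mapsto\zeta_u$ sends the strip onto the unit disc $\mathbb D$. For a function $h$ on $\mathbb D$ write
\[
 \frac{\sqrt\alpha\,h(\zeta_u)}{\cos\alpha u}=\int e^{u\omega}\widehat h(\omega)\,d\omega,\qquad
 \|h\|_w^2=\int\frac{|\widehat h|^2}w.
\]
We have $\cos\alpha(u+u')=\cos\alpha u\cos\alpha u'\,(1-\zeta_u\zeta_{u'})$. Comparing reproducing kernels with the Szeg\H o and Bergman kernels, we find that $\|h\|_{w_0}$ is the Hardy norm $\|h\|_2$ and that
\[
 \|h\|_{w_1}^2=\frac1{\pi\alpha}\int_{\mathbb D}\frac{|h|^2}{|1+\zeta^2|}\,dA.
\]
For the norm $\|\cdot\|_w$, the matrix $H$ is the Gram matrix of the first $n$ coefficient functionals. Hence, for a polynomial $h$ of degree less than $n$, the number $h^*H^{-1}h$ is the minimum of $\|\widetilde h\|_w^2$ over $\widetilde h\equiv h\pmod{\zeta^n}$. By \eqref{eq:weights}, every such $\widetilde h$ satisfies
\begin{equation}\label{eq:form}
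 0\le\mathfrak q(h):=h^*H^{-1}h-\|h\|_2^2
 \le\|\widetilde h-h\|_2^2+\frac C\eta\int_{\mathbb D}\frac{|\widetilde h|^2}{|1+\zeta^2|}\,dA.
\end{equation}

Take $h=h_p=(\zeta^n-\zeta_p^n)/(\zeta-\zeta_p)$. The point $\zeta_p$ stays away from $\pm\ii$, and $1-|\zeta_p|\asymp d(p)$. Let $l$ be the linear polynomial agreeing with $1/(\zeta-\zeta_p)$ at $\pm\ii$, and put
\[
 r(\zeta)=\frac{l(\zeta)}m\sum_{j<m}(-\zeta^2)^j,\qquad \widetilde h=h_p-\zeta^nr.
\]
Then $\|\widetilde h-h\|_2^2\le C/m$. In fixed neighbourhoods of $\pm\ii$ in $\mathbb D$, the function $1/(\zeta-\zeta_p)-r$ is bounded both by $C$ and by $Cm|1+\zeta^2|$. These neighbourhoods contribute at most $Cm/n+C|\zeta_p|^{2n}$ to the integral in \eqref{eq:form}. The rest of the disc contributes at most
\[
 \frac Cn+C\sum_{j<n}\frac{|\zeta_p|^{2j}}{n-j}\le\frac C{n\,d(p)}+Cn|\zeta_p|^n.
\]
Here $|\zeta_p|^n\le e^{-c_0\sqrt n}$. The choice $m=\lceil\sqrt{n\eta}\,\rceil$ gives $\mathfrak q(h_p)\le C/(\sqrt{n\eta}\,d(p))$. Finally, the Hardy inner product of $h_p$ and $h_{\bar q}$ is $(1-\zeta_p^n\zeta_q^n)/(1-\zeta_p\zeta_q)$. The Cauchy--Schwarz inequality for $\mathfrak q$ completes the proof.
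\end{proof}

\begin{lemma}\label{lem:factor}
Suppose that $n\eta\to\infty$, $n^{-1/3}\le v_n\le\gamma/2$ and $\eta/v_n\to0$. Then $N(\bp;\bq)/(\Pi(\bp)\Pi(\bq))\to1$, uniformly when all variables are within $v_n/4$ of $\gamma/2-v_n$.
\end{lemma}
\begin{proof}
If $K$ is replaced by $\alpha/\cos\alpha(p+q)$, Cauchy's determinant evaluates the quotient as
\[
 \alpha^k\frac{\Pi(\alpha\bp)\Pi(\alpha\bq)}{\Pi(\bp)\Pi(\bq)}
 \prod_{i,j}\frac{\sin(2\eta+\gamma-p_i-q_j)}{\sin\alpha(\gamma-p_i-q_j)},
\]
which tends to $1$. The difference between the two quotients is analytic. Consider the torus centred at $\gamma/2-v_n$ whose radii are $v_n$ times distinct fixed numbers in $(\frac14,\frac12)$. There the product of the factors $b$ is $O(v_n^{k^2})$, and $|\Pi(\bp)\Pi(\bq)|\asymp v_n^{k(k-1)}$. The determinants differ by $o(v_n^{-k})$, by Lemma~\ref{lem:kernel}. The maximum principle gives the assertion.
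\end{proof}

\subsection{The phase and its descent curves}
The integral in \eqref{eq:laplace}, with $\gamma$ replaced by $\gamma/2$, $3\gamma/2$ and $\pi/4$, gives for small $v$
\[
 \Theta'(v)=\int e^{v\omega}\,2\cosh(\gamma\omega/2)\,w\,d\omega,\qquad
 \Lambda'(v)=\int\frac{e^{v\omega}\,w}{2\cosh(\gamma\omega/2)}\,d\omega.
\]
Hence $0<\sgc<\frac14$. The function $2\sgc\cosh(\gamma\omega/2)-1/(2\cosh(\gamma\omega/2))$ increases with $|\omega|$ and has integral zero against $w$. Its second moment is therefore positive, so $E_0'''(0)>0$.

As $\eta\to0$, expansion of the two factors of $G$ gives
\begin{equation}\label{eq:smallphase}
 \frac{\Theta(v)}\eta\to4\tan2v,\qquad
 \frac{\sigma\Theta(v)-\Lambda(v)}\eta\to\frac2\pi\,\phi_B(2v),\qquad
 \phi_B(\omega)=\frac{\omega-B\sin\omega}{\cos\omega},
\end{equation}
where $\sigma$ is any constant and $B=\frac\pi2(1-4\sigma)$. The convergence is locally uniform in $-\frac\pi4<\re v<\frac{3\pi}4$, $v\ne\frac\pi4$. The critical points of $\phi_B$ solve $\cos\omega+\omega\sin\omega=B$. It follows that $E_0'''(0)\sim16\eta/\pi$ and that, uniformly for $0<v\le\frac\pi4-\varepsilon$,
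\begin{equation}\label{eq:saddle}
\begin{gathered}
 \sigma(v)\to\frac14-\frac{\cos2v+2v\sin2v}{2\pi},\\
 E_v(v)\sim-\frac{2\eta}\pi(\sin2v-2v\cos2v),\qquad
 E_v''(v)\sim\frac{16\eta v}{\pi\cos2v}.
\end{gathered}
\end{equation}
Uniformity at $v=0$ holds because $E_v(v)/v^3$ and $E_v''(v)/v$ are analytic there.

For $\frac\pi4<\rho<\frac\pi2$, let $\mathcal T_\rho$ be the triangular contour formed by the rays $\arg v=\pm\pi/3$ and the line $\re v=\rho$.

\begin{lemma}\label{lem:descent}
We have $\re\phi_1(2v)<0$ on $\mathcal T_\rho\setminus\{0\}$. Let $0<v_0<\frac\pi4$ and $B=\cos2v_0+2v_0\sin2v_0$. Then there is a smooth Jordan curve around $\frac\pi4$ in $0<\re v<\frac\pi2$, passing vertically through $v_0$, on which $\re\phi_B(2v)$ has its unique maximum at $v_0$.
\end{lemma}
\begin{proof}
Write $2v=X+\ii Y$. The sign of $\re\phi_1$ is that of
\[
 \cos X\,(X\cosh Y-\sin X)-Y\sin X\sinh Y.
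\]
This is negative for $\frac\pi2<X<\pi$. For $0<X\le\frac\pi2$ and $|Y|=\sqrt3X$, its quotient by $\sin X$ is at most $\cosh Y-1+Y^2/6-Y\sinh Y<0$.

In the second assertion $1<B<\frac\pi2$. For $Y>0$, the equation $\im\phi_B=0$ is
\[
 \frac{Y\cos X}{\sinh Y}+\frac{X\sin X}{\cosh Y}=B.
\]
Its solutions with $0\le X\le\pi$ stay in a compact subset of $0<X<\pi$. They can approach the real axis only at $2v_0$ and at the other real critical point, which lies in $(\frac\pi2,\pi)$. Follow the path of steepest descent upwards from $2v_0$, continuing along a descending branch at any nonreal critical point. It must end at that second real point. Adjoin its mirror image and smooth any corners.
\end{proof}

\section{The Tracy--Widom and crossover regimes}\label{sec:edge}
\subsection{Convergence of the limiting series}\label{sec:series}
Let $\lambda<\infty$. In \eqref{eq:limit} take $V_i=\lambda(\frac12+\ii X_i)$ and $W_i=\lambda(\frac12-\ii Y_i)$, and write $X_{ij}=X_i-X_j$. For $u,u'>0$,
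\[
 \log\left|\frac{u+\ii X}{u'+\ii X}\right|=\int_0^\infty\cos(\omega X)\,\frac{e^{-u'\omega}-e^{-u\omega}}\omega\,d\omega.
\]
In particular $\log|(2+\ii X)/(1+\ii X)|$ is a positive definite function. By Cauchy's determinant, the rational factor in \eqref{eq:limit} therefore has modulus at most $\lambda^{-k}\sqrt{\Xi(X)\Xi(Y)}$, where
\[
 \Xi(X)=\prod_{i,j}\frac{|2+\ii X_{ij}|}{|1+\ii X_{ij}|^2}\prod_{i\ne j}|X_{ij}|
 =\det\left[\frac1{\varepsilon+\ii X_{ij}}\right]
 \prod_{i,j}\frac{|2+\ii X_{ij}|\,|\varepsilon+\ii X_{ij}|}{|1+\ii X_{ij}|^2}
\]
for any $0<\varepsilon\le\frac14$. Hadamard's inequality bounds the determinant by $\varepsilon^{-k}$. The logarithm of the last product is
\[
 \int_0^\infty\Bigl|\sum_je^{\ii\omega X_j}\Bigr|^2\,\frac{1-e^{-\varepsilon\omega}-(1-e^{-\omega})^2}\omega\,d\omega.
\]
The fraction is at most $\varepsilon-\omega/4$ for $\omega\le1$ and is negative for $\omega\ge1$. So the integral is at most $4\varepsilon^2k^2$. Taking $\varepsilon=1/(4\sqrt k)$ gives $\Xi\le(6\sqrt k)^k$, and hence
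\[
 |\mathcal S_k(t;\lambda)|\le\frac{(C_\lambda\sqrt k\,e^{-\lambda t})^k}{k!},
\]
with $C_\lambda$ independent of $k$ and $t$. The series converges locally uniformly, $F_\lambda$ is continuous, and $F_\lambda(+\infty)=1$.

\subsection{Vanishing weights}\label{sec:vanishing}
Assume the hypothesis of Theorem~\ref{thm:limits}(1), and let $s$ be any integer sequence with $(n\sgc-s)/(\kappa n^{1/3})\to t$. It suffices to prove
\begin{equation}\label{eq:goal}
 \PP_{n,x}(\xi_n>s)\longrightarrow F_\lambda(t).
\end{equation}
Passing to subsequences, we may assume that $\eta\to\eta_*\in[0,\pi/4]$. Put
\[
 \delta=\left(\frac2{nE_0'''(0)}\right)^{1/3}\asymp(n\eta)^{-1/3},\qquad\nu=2\delta\tan\eta,
\]
and use the variables $p=\gamma/2-\delta V$, $q=\gamma/2-\delta W$ and $r=t+\nu y$. Then $c/\delta\to\lambda$. By Taylor expansion and Lemma~\ref{lem:kernel}, locally uniformly for $\re V,\re W>0$,
\begin{equation}\label{eq:local}
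 \cos\eta\;G(p)\psi_y(p)\to e^{V^3/3-rV},\qquad
 \delta K(p,q)\to\frac1{V+W},\qquad\frac{b(p+q)}c\to1+\frac{V+W}\lambda.
\end{equation}
Likewise $c^{-1}\sin(p_j-p_i+2\eta)\to1+(V_i-V_j)/\lambda$.

Suppose first that $\eta_*=0$. We use nested contours, in the manner of \cite{BC}. Fix $\frac\pi4<\rho_1<\cdots<\rho_k<\frac\pi2$, and let $\CC_j$ be $\delta+\mathcal T_{\rho_j}$ in the coordinate $v=\gamma/2-p$. For $i<j$, the $i$th triangle translated by $2\eta$ lies inside the $j$th, at distance at least $\eta$ from its boundary. Thus the contours are admissible, and every factor of $D$ has modulus at least $c_0\eta$. On them,
\begin{equation}\label{eq:dominate}
\begin{gathered}
 |G(p)|\le Ce^{-c_0|V|^3},\qquad|\psi_y(p)|\le Ce^{-c_0\nu y},\\
 \left|\frac{N(\bp;\bq)}{D(\bp)D(\bq)}\right|\le C\Bigl(\frac c\delta\Bigr)^k\Bigl(1+\sum_i(|V_i|+|W_i|)\Bigr)^{k^2}.
\end{gathered}
\end{equation}
Near the vertex, the first bound follows from $nE_0(v)=\frac13V^3(1+O(v^2))$ and $(s-n\sgc)\Theta(v)=O(|V|)$. Elsewhere it follows from \eqref{eq:smallphase} and Lemma~\ref{lem:descent}. The second bound follows from
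\begin{equation}\label{eq:theta}
 |\theta(p)|^2=1-\frac{c\sin(2\re v)}{|\sin(\gamma+v)|^2}.
\end{equation}
The third uses $|K|\le C/\delta$ and $\delta\le C\eta$.

The sums over $y_i$ are Riemann sums of mesh $\nu$. The scale factors cancel, because $(c/\delta)\,\delta^2=\nu\cos^2\eta$. Dominated convergence gives $S_k\to\mathcal S_k(t;\lambda)$, with all variables on the wedge $1+e^{\pm\ii\pi/3}\mathbb R_+$. Open these wedges simultaneously to a vertical line. No pole is met, since the common contour remains a graph over the imaginary axis. Theorem~\ref{thm:exact} now proves \eqref{eq:goal} when $\eta_*=0$. This includes every case with $\lambda<\infty$.

\subsection{The two tails}
\begin{proof}[Proof of Proposition~\ref{prop:F}]
By \eqref{eq:goal}, the function $F_\lambda$ is nondecreasing with values in $[0,1]$. By \eqref{eq:bonf}, $\mathcal S_1-\mathcal S_2\le1-F_\lambda\le\mathcal S_1$. Here
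\[
 \mathcal S_1(t;\lambda)=\int_t^\infty\bigl(K_{\Ai}(r,r)+\lambda^{-1}\Ai(r)^2\bigr)dr,
\]
while the line $\re V=\sqrt t$ gives $\mathcal S_2=O(e^{-\frac83t^{3/2}})$. This proves \eqref{eq:tail}.

It remains to show that $F_\lambda(-\infty)=0$. Take $n,x,s$ as in Section~\ref{sec:vanishing}. Let $\chi$ be real, continuous and compactly supported in $(t,\infty)$, with $\int\chi\Ai=\sqrt\lambda$. Put
\[
 X=\sqrt\nu\sum_y\chi(t+\nu y)R_y[\varnothing].
\]
In the following limits, first $U\to0$ and then $n\to\infty$. By \eqref{eq:recursion}, $\sum_y\|R_y[\varnothing]\|_0^2\le1$. Hence $\limsup\|X\|_0\le\|\chi\|_{L^2}$.

Fix $u\in P$. Lemma~\ref{lem:kernel} shows that $N(0;0)\to1$, and that $N(p;0)$ is bounded on the triangle and tends to $1$ for fixed $V$. Thus \eqref{eq:nodes}, \eqref{eq:local} and \eqref{eq:dominate} give
\[
 \|e(u)\|^2\to1,\qquad\langle e(u),X\rangle\to\lambda^{-1/2}\int\chi\Ai=1,\qquad
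 \|X\|^2\to\langle\chi,K_{\Ai}\chi\rangle+1.
\]
Since $K_{\Ai}$ is a projection, $\limsup\|e(u)-X\|\le\|\chi\|_{L^2}$. Therefore $\limsup\|e(u)\|_0\le2\|\chi\|_{L^2}$.

As $U\to0$, the ratio $\|e(u)\|_0^2/\|e(u)\|^2$ tends to $\PP_{n-1,x}(\xi_{n-1}>s-1)$. By \eqref{eq:goal} this tends to $F_\lambda(t)$. Optimizing over $\chi$ gives
\[
 F_\lambda(t)\le\frac{4\lambda}{\int_t^\infty\Ai(r)^2\,dr}.
\]
The integral diverges as $t\to-\infty$.
\end{proof}

\subsection{Weights bounded away from zero}
Now suppose that $\eta_*>0$, so that $\lambda=\infty$. There is no longer room for arbitrarily many nested contours. We first construct a single curve, with all parameters at their limiting values. Let $\mathfrak u(p)=\lim n^{-1}\log|G(p)|$.

\begin{lemma}\label{lem:curve}
There is a Jordan curve $\CC$, symmetric about the real axis, which near $p=\gamma/2$ consists of the rays $\arg v=\pm\pi/3$. At its other points, $0<\re v<\pi/2$ and $\mathfrak u+\log^+|\zeta_p|<0$. If $\eta\ge\pi/6$, it surrounds $0$ and lies in $\re p>-\gamma/2$. If $\eta<\pi/6$, it surrounds $[-2\eta,\gamma/2)$.
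\end{lemma}
\begin{proof}
In the strip, $|\zeta_p|\le1$. The function $\mathfrak u$ is harmonic there, except for the value $+\infty$ at $0$ and possibly $-\infty$ at $-2\eta$. It vanishes on the right boundary and at infinity. On the left boundary $|\zeta_p|=1$ and $|b(p)|=|\sin p|$, so
\[
 \mathfrak u=(1-2\sgc)\log\left|\frac{\sin p}{a(p)}\right|+\sgc\log\left|\frac{\sin(2\gamma-p)}{a(p)}\right|<0.
\]
Indeed $|\sin(X+\ii Y)|^2=\sin^2X+\sinh^2Y$, and for $\frac\pi4\le\gamma<\frac\pi2$ we have $\sin^2\frac\gamma2<\sin^2\frac{3\gamma}2$ and $\sin^2\frac{5\gamma}2\le\sin^2\frac{3\gamma}2$.

Since $E_0'''(0)>0$, the rays initially lie in $\{\mathfrak u<0\}$. By the minimum principle, the component containing one of them contains $-2\eta$ or reaches the left boundary. So the ray can be continued within $\{\mathfrak u<0\}$ to $-2\eta$ or to $-\gamma/2$. If $\eta\ge\pi/6$, the point $-2\eta$ is outside the strip, and we stop just to the right of $-\gamma/2$.

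If $\eta<\pi/6$ and $-2\eta<-\gamma/2$, continue along $[-2\eta,-\gamma/2]$. On this segment
\[
 \mathfrak u+\log^+|\zeta_p|=(1-\sgc)\log\left|\frac{\sin p}{a(p)}\right|+\sgc\log\left|\frac{\sin(p+2\eta)}{b(p)}\right|<0,
\]
because $\gamma+4\eta<\pi$ and $2\eta<\gamma$. Thus for every $\eta<\pi/6$ the path can end to the left of $-2\eta$. By reflection and a small perturbation, make it a simple arc in the open upper half-plane, apart from its endpoints. Adjoin its mirror image.
\end{proof}

Translate $\CC$ so that its vertex is $\gamma/2-\delta$, where $\gamma$ now depends on $n$. If $\eta_*\ge\pi/6$, its width is less than $2\eta$ for large $n$. Then $\CC_1=\cdots=\CC_k=\CC$ is admissible, \eqref{eq:dominate} holds, and the argument of Section~\ref{sec:vanishing} proves \eqref{eq:goal}.

Let $0<\eta_*<\pi/6$. We shall replace the vector in \eqref{eq:recursion}, at each step, by one localized near the saddle. For each $n$, choose $U$ so close to $0$ that the estimates for $G$ and $K$ hold for $G_U$ and $K_U$, and that $\|[\varnothing]\|_0^2=\PP_{n,x}(\xi_n>s)+o(1)$. Let
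\[
 \DD=\{-\varepsilon\le\re p\le\gamma/2-\delta/2,\ |\im p|\le\varepsilon\},
\]
with $\varepsilon$ so small that $\DD-2\eta$ stays a fixed distance inside $\CC$. Let $\Gamma\subset\DD$ consist of the two straight segments of $\CC$ of length $\varepsilon/2$ at its vertex. Then $|G_U|\max(1,|\zeta_p|)^n\le e^{-c_0n}$ on $\CC\setminus\Gamma$.

Let $\mathfrak B$ be the Blaschke product of $\DD$ with zero set $P$, taken real on the real axis. The Riemann map of the rectangle extends across its right side with nonzero derivative. Hence $|\mathfrak B|\le(1-c_0\delta)^s\le e^{-c_0'n^{2/3}}$ on $\Gamma$, while $|\mathfrak B|=1$ on $\partial\DD$. For $\Phi$ analytic on $\DD$ put
\begin{equation}\label{eq:interp}
 \mathcal I\Phi(p)=\sum_{u\in P}\frac{\mathfrak B(p)\Phi(u)}{\mathfrak B'(u)(p-u)}
 =\Phi(p)-\oint_{\partial\DD}\frac{\mathfrak B(p)\Phi(p')}{\mathfrak B(p')(p'-p)}\frac{dp'}{2\pi\ii}.
\end{equation}
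The first expression also makes sense for the vectors $e(\bu)$. Define
\[
 \mathcal J_\by\Phi=\int_{\Gamma^k}\frac{\Phi(\bp)}{D(\bp)}\prod_iG_U(p_i)\psi_{y_i}(p_i)\frac{dp_i}{2\pi\ii},\qquad
 X_\by=\mathcal J_\by\,\mathcal I^{\otimes k}e.
\]
These vectors are real, by conjugation symmetry. Call a quantity \emph{negligible} if it is $O(e^{-\sqrt n-c_0\delta\sum y_i})$, the sum running over all its indices.

\begin{lemma}\label{lem:localize}
For fixed $k$, both $\|R_yX_\by-X_{(\by,y)}\|$ and $\|X_\by\|^2-(\mathcal J_\by\otimes\mathcal J_\by)N_U$ are negligible.
\end{lemma}
\begin{proof}
If $X$ is a linear combination of the vectors $e(\bu)$ and $\Phi$ is antisymmetric, let $X[\Phi]$ be the same combination of the values $\Phi(\bu)$. Apply \eqref{eq:interp} in each variable. It shows that $X_\by[\Phi]-\mathcal J_\by\Phi$ is negligible whenever $\Phi$ is analytic and bounded by $n^C$ on $\DD^k$.

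Now let $\Phi$ be antisymmetric in $k+1$ variables and analytic for $-\gamma<\re p_i<\gamma/2$. Suppose that $|\Phi|\le n^C\prod_i\max(1,|\zeta_{p_i}|)^n$ on $(\CC\cup\DD)^{k+1}$. By \eqref{eq:nodes}, $(R_yX_\by)[\Phi]=X_\by[\Phi']$, where
\[
 \Phi'(\bp)=\oint_\CC\frac{G_U(p)\psi_y(p)\Phi(\bp,p)}{\prod_i\sin(p-p_i+2\eta)}\frac{dp}{2\pi\ii}.
\]
Indeed, when the $p_i$ are distinct points of $P$, the zeros of $G_U$ cancel the poles at $p_i-2\eta$. The function $\Phi'$ is analytic on $\DD^k$ and is bounded there by $n^Ce^{-c_0\delta y}$. Replacing $\CC$ by $\Gamma$ makes an exponentially small error. Hence both $(R_yX_\by)[\Phi]$ and $X_{(\by,y)}[\Phi]$ differ negligibly from $\mathcal J_{(\by,y)}\Phi$.

Since $\eta$ is bounded below, \eqref{eq:weights} gives $1/w\le C/w_0$, and so $\|H^{-1}\|\le C$. Therefore $N_U$ satisfies the bound imposed on $\Phi$ in each of its two groups of variables. By \eqref{eq:nodes}, $\|X\|^2=(X\otimes X)[N_U]$. Applying the preceding estimates to the two groups in turn proves both assertions.
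\end{proof}

Summing over $y_1\le\cdots\le y_k$, put $\widetilde S_k=\sum\|X_\by\|^2$ and $T_k=\sum\|X_\by\|_{y_k}^2$, with $T_0=\|[\varnothing]\|_0^2$. The bounds \eqref{eq:dominate} hold on $\Gamma$, so $\widetilde S_k\to\mathcal S_k(t;\infty)$. Lemma~\ref{lem:localize} and \eqref{eq:recursion} give
\[
 0\le T_k\le\widetilde S_k,\qquad T_k=\widetilde S_k-T_{k+1}+o(1).
\]
Thus every limit point of $T_0$ lies between any two consecutive partial sums of the series for $F_\infty(t)$. This completes the proof of Theorem~\ref{thm:limits}(1).

\section{The Gumbel regime, the Rayleigh regime, and the threshold}\label{sec:small}
\subsection{Location of the saddle}
Assume the hypotheses of Theorem~\ref{thm:limits}(2). Then $n\eta^4\to0$ and $\liminf4n\eta/(\pi\log n)>1$. By \eqref{eq:saddle}, $\mu_n(\frac\pi4-\varepsilon)\to0$ for small fixed $\varepsilon$, while $\mu_n(0+)=\infty$. So $v_n$ exists and is less than $\frac\pi4-\varepsilon$. It satisfies
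\begin{equation}\label{eq:root}
 (1+o(1))\frac{4n\eta}\pi(\sin2v_n-2v_n\cos2v_n)=\log\frac1{n\eta^2v_n^2}+O(1).
\end{equation}
Put $m_n=n\eta v_n^3$. The left side is of order $m_n$, and $n\eta^2v_n^2=m_n^{2/3}(n\eta^4)^{1/3}$. Hence $m_n\asymp\log(1/(n\eta^4))\to\infty$.

Now let $\delta=(nE_{v_n}''(v_n))^{-1/2}\asymp(n\eta v_n)^{-1/2}$. We have $(\delta/v_n)^2\asymp1/m_n$ and $(\eta/\delta)^6\asymp(n\eta^4)^2m_n$. Therefore
\begin{equation}\label{eq:scales}
 \eta\ll\delta\ll v_n.
\end{equation}

\subsection{The Gumbel law}
Take $s=\lfloor n\sigma(v_n)-t/(2\Theta(v_n))\rfloor$, and pass to a subsequence on which $v_n\to v_0$. If $v_0>0$, use the smooth curve of Lemma~\ref{lem:descent}. If $v_0=0$, use one of its triangles. Translate it by $v_n-v_0$, and let $\CC_j$ be the outer parallel curve, or parallel triangle, at distance $j\delta$. By \eqref{eq:scales} these contours are admissible, and every factor of $D$ has modulus at least $c_0\delta$.

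Write $p=\gamma/2-v_n-\delta V$, and similarly for $q$ and $W$. On the contours,
\[
 e^{-nE_{v_n}(v_n)}G(p)\to e^{V^2/2-t/2},\qquad
 \bigl|e^{-nE_{v_n}(v_n)}G(p)\bigr|\le Ce^{-c_0|V|^2}.
\]
Away from $v_n$ the bound follows from \eqref{eq:smallphase} and Lemma~\ref{lem:descent}. Near $v_n$ it follows from Taylor's formula. In the case $v_0=0$, the quadratic and cubic terms both have negative real part in the directions $\pm\pi/3$, and the cubic term dominates the remainder. The displacement by $j\delta$ changes the exponent by $O(1+|V|+|V|^2\delta/v_n)$. The term $(s-n\sigma(v_n))\Theta(v)$ is $O(1+|V|\delta/v_n)$. Neither affects the bound.

We also have
\[
 \frac{N(\bp;\bq)}{D(\bp)D(\bq)}\to1,\qquad
 \left|\frac{N(\bp;\bq)}{D(\bp)D(\bq)}\right|\le C(1+R)^{k^2},\qquad R=\max_i(|V_i|,|W_i|).
\]
For $\delta R\le v_n/4$ this is Lemma~\ref{lem:factor}, since $\Pi/D\to1$ by \eqref{eq:scales}. For larger $R$, use $|b(p_i+q_j)|\le C\delta R$ and $|K|\le C/\delta$.

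Finally let $p_n=\gamma/2-v_n$. Then $-\log\theta(p_n)\asymp\eta v_n\to0$, and $\log\theta(p)/\log\theta(p_n)\to1$ for fixed $V$. By \eqref{eq:theta}, $|\theta|\le e^{-c_0\eta v_n}$ on the contours. The ordered sum over $\by$ is thus a dominated Riemann sum, asymptotic to
\[
 \frac1{k!}\Bigl(\sum_{y\ge0}\psi_y(p_n)^2\Bigr)^k=\frac1{k!\,(c\sin2v_n)^k}.
\]
Each of the $2k$ Gaussian integrals contributes $\delta/\sqrt{2\pi}$. Dominated convergence gives
\[
 S_k=(1+o(1))\frac{(\mu_n(v_n)e^{-t})^k}{k!}\longrightarrow\frac{e^{-kt}}{k!}.
\]
Theorem~\ref{thm:exact} proves Theorem~\ref{thm:limits}(2).

\subsection{The Rayleigh law}
Assume the hypotheses of Theorem~\ref{thm:limits}(3), and take $s=\lfloor t\,x^{-1/4}e^{n\sqrt x/\pi}\rfloor$. Then $s\to\infty$, $s\le n^{1-\varepsilon}$ for some $\varepsilon>0$, and $ns\eta^2\to0$. The circles $|p|=js\eta$, $1\le j\le k$, are admissible. Uniformly on them,
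\[
 G(p)=(\alpha\sin\gamma)^{-n}\exp\left(\frac{2s\eta}p+O\Bigl(n\eta|p|+\frac{s\eta^2}{|p|^2}\Bigr)\right)
 =(1+o(1))\,e^{-n\sqrt x/\pi}\,e^{2s\eta/p}.
\]
Lemma~\ref{lem:factor}, with $v_n=\gamma/2$, gives $N/(D(\bp)D(\bq))\to1$ uniformly. The ordered sum over $\by$ is asymptotic to $(2\eta)^{-k}/k!$. The residue of $e^{2s\eta/p}$ is $2s\eta$, which has the same order as the integral of its modulus. Hence
\[
 S_k=(1+o(1))\frac{\bigl(2\eta s^2e^{-2n\sqrt x/\pi}\bigr)^k}{k!}\longrightarrow\frac{t^{2k}}{k!}.
\]
Theorem~\ref{thm:exact} completes the proof of Theorem~\ref{thm:limits}.

\subsection{The threshold}
\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
If $\beta<\pi/2$, then $x^{-1/4}e^{n\sqrt x/\pi}=n^{1/2+\beta/\pi+o(1)}$, and Theorem~\ref{thm:limits}(3) applies.

If $\pi/2<\beta<\infty$, then $m_n\asymp\log n\asymp n\eta$. So $v_n$ is bounded below, and \eqref{eq:root} gives $2v_n\to\vartheta$. The fluctuation scale $1/\Theta(v_n)$ is $o(n)$, and \eqref{eq:saddle} gives the limit of $\sigma(v_n)$.

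If $\beta=\infty$, pass to a subsequence on which part (1) or part (2) of Theorem~\ref{thm:limits} applies. In the latter case $m_n=O(\log n)$ forces $v_n\to0$. In both cases the fluctuations are $o(n)$, and $\xi_n/n\to\frac14-\frac1{2\pi}$.
\end{proof}

\appendix
\section{Special values}
The following evaluations test the normalizations and are not used in the proofs. For $n=s=1$ we have
\[
 \Res_0G=\frac c{\alpha\sin\gamma},\qquad N(0;0)=\frac{\alpha^2\sin^3\gamma}c,\qquad\sum_y\psi_y(0)^2=\frac1{c\sin\gamma}.
\]
Thus $S_1=1$ and $\PP_{1,x}(\xi_1>1)=0$. At $x=1$ we have $\Theta'(0)=2\sqrt3$ and $E_0'''(0)=3$. This gives $\sgc=1-\sqrt3/2$ and $\kappa=2^{-4/3}3^{-1/6}$, the constants of \cite{CP25,Li}. At $x=2$ we obtain $\sgc=\frac12-\frac1{2\sqrt2}$, the diagonal point of the arctic circle.

\begin{thebibliography}{99}
\bibitem{Agg} A. Aggarwal, \emph{Arctic boundaries of the ice model on three-bundle domains}, Invent. Math. 220 (2020).
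\bibitem{ACJ} A. Ayyer, S. Chhita and K. Johansson, \emph{GOE fluctuations for the maximum of the top path in alternating sign matrices}, Duke Math. J. 172 (2023).
\bibitem{BC} A. Borodin and I. Corwin, \emph{Macdonald processes}, Probab. Theory Related Fields 158 (2014).
\bibitem{Buf} A. Bufetov, \emph{Limit shape for domain-wall six-vertex model}, arXiv:2609.20576.
\bibitem{BO} A. Bufetov and E. Obukhov, \emph{The limit shape of uniform alternating sign matrices}, arXiv:2612.02173.
\bibitem{CCP} L. Cantini, F. Colomo and A. G. Pronko, \emph{Integral formulas and antisymmetrization relations for the six-vertex model}, Ann. Henri Poincar\'e 21 (2020).
\bibitem{CP08} F. Colomo and A. G. Pronko, \emph{Emptiness formation probability in the domain-wall six-vertex model}, Nuclear Phys. B 798 (2008).
\bibitem{CP10} F. Colomo and A. G. Pronko, \emph{The arctic curve of the domain-wall six-vertex model}, J. Stat. Phys. 138 (2010).
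\bibitem{CP24} F. Colomo and A. G. Pronko, \emph{Evaluation of integrals for the emptiness formation probability in the square-ice model}, arXiv:2405.04358.
\bibitem{CP25} F. Colomo and A. G. Pronko, \emph{Frozen-corner enumeration of alternating sign matrices}, arXiv:2509.14006.
\bibitem{CTW} D. B. Creamer, H. B. Thacker and D. Wilkinson, \emph{Gelfand--Levitan method for operator fields}, Phys. Rev. D 21 (1980).
\bibitem{GK} V. Gorin and R. Kenyon, \emph{Six-vertex model with rare corners and random restricted permutations}, arXiv:2408.14446.
\bibitem{Iz} A. G. Izergin, \emph{Partition function of the six-vertex model in a finite volume}, Soviet Phys. Dokl. 32 (1987).
\bibitem{IK} A. G. Izergin and V. E. Korepin, \emph{The quantum inverse scattering method approach to correlation functions}, Comm. Math. Phys. 94 (1984).
\bibitem{J05} K. Johansson, \emph{The arctic circle boundary and the Airy process}, Ann. Probab. 33 (2005).
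\bibitem{J07} K. Johansson, \emph{From Gumbel to Tracy--Widom}, Probab. Theory Related Fields 138 (2007).
\bibitem{KBI} V. E. Korepin, N. M. Bogoliubov and A. G. Izergin, \emph{Quantum Inverse Scattering Method and Correlation Functions}, Cambridge University Press, 1993.
\bibitem{Li} Y. Li, \emph{The Colomo--Pronko conjecture for frozen-corner alternating sign matrices}, arXiv:2609.14351.
\bibitem{Liao} Y. Liao, \emph{The Airy line ensemble at the edge of uniform alternating sign matrices}, arXiv:2609.20603.
\bibitem{LZ} Y. Liao and J. Zhang, \emph{Arctic edge fluctuations of the domain-wall six-vertex model}, arXiv:2612.09921.
\bibitem{MRR} W. H. Mills, D. P. Robbins and H. Rumsey, \emph{Alternating sign matrices and descending plane partitions}, J. Combin. Theory Ser. A 34 (1983).
\bibitem{St} J.-M. St\'ephan, \emph{Free fermions at the edge of interacting systems}, arXiv:1901.02770.
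\bibitem{TW} C. A. Tracy and H. Widom, \emph{Level-spacing distributions and the Airy kernel}, Comm. Math. Phys. 159 (1994).
\bibitem{ZJ} P. Zinn-Justin, \emph{Six-vertex model with domain wall boundary conditions and one-matrix model}, Phys. Rev. E 62 (2000).
\end{thebibliography}
\end{document}
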